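\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\title{Commutative Banach algebras of finite Hochschild dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{propn}[thm]{\sc Proposition}
\newtheorem{lemma}[thm]{\sc Lemma}
\newtheorem{coroll}[thm]{\sc Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{\sc Definition}
\newtheorem*{notn}{\sc Notation}
\theoremstyle{remark}
\newtheorem*{remstar}{\sc Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\ball}{A_{[1]}}
\newcommand{\ptp}{\mathbin{\widehat\otimes}}
\newcommand{\veps}{\varepsilon}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\ess}[1]{\Vert #1\Vert_\circ}
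\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\db}{db}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\begin{document}
\maketitle

\begin{abstract}
We prove that if the continuous Hochschild cohomology of a commutative Banach algebra vanishes in some positive degree for all coefficient modules, then its character space is totally disconnected. Conversely, every infinite, totally disconnected, compact metrizable space is the character space of a Banach function algebra of bidimension two. Together these results determine the compact metrizable spaces that support a commutative Banach algebra of finite bidimension.
\end{abstract}

\section{Introduction}

For the function algebras of algebraic and differential geometry, homological dimension measures the size of the underlying space. The coordinate ring of a smooth affine variety of dimension $d$ has Hochschild dimension $d$, and so does the Fr\'echet algebra of smooth functions on a $d$-manifold \cite{Ogn}.

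The corresponding invariant of a Banach algebra $A$ is its \emph{bidimension} $\db A$, the least $d$ such that $\cH^n(A,X)=0$ for all $n>d$ and all Banach $A$-bimodules $X$. Its relation to the character space $\Phi_A$ is much less well understood. The main general result is Helemskii's global dimension theorem: if $A$ is commutative and $\Phi_A$ is infinite, then $\db A\geq2$ \cite{Hel}. The value $2$ is attained by $C(Z)$ when $Z$ is an infinite compact metrizable space with an empty derived set of finite order \cite{Tab}. The value $\infty$ is attained by group algebras of non-compact abelian groups \cite{She}, by $C(Z)$ for certain non-metrizable $Z$ \cite{Mor}, and by Banach algebras of smooth functions \cite{Kle}; see \cite{Sel} for further classes.

These computations depend on special features of the algebras concerned. They leave open the question of whether \emph{any} commutative Banach algebra of finite bidimension can have an interval, a disc, or some other non-trivial connected space as its character space. As far as we know, the literature does not settle this even for $C[0,1]$ or the disc algebra (see \cite{Hel,Hel31} for the problem of computing such dimensions). Nor do we know of an earlier example of finite bidimension whose character space is not scattered.

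In this paper we answer the question. We prove that
\begin{itemize}
\item[$(i)$] if $A$ is a commutative Banach algebra and $\db A<\infty$, then $\Phi_A$ is totally disconnected;
\item[$(ii)$] every infinite, totally disconnected, compact metrizable space, such as the Cantor set, is the character space of a Banach function algebra of bidimension $2$.
\end{itemize}
In $(i)$ we do not assume that $A$ is unital, semisimple or separable, or that it has the approximation property. By $(ii)$, no stronger conclusion about $\Phi_A$ is possible in the compact metrizable case.

\subsection*{Overview of the paper}
Statements $(i)$ and $(ii)$ are Theorems \ref{t:main} and \ref{t:example}. The proof of the first uses the two extreme summands in the Hodge decomposition of Hochschild cohomology \cite{GS}, which was set up for Banach algebras by Choi \cite{Choi}. In Section~\ref{s:Harr} we use symmetric (Harrison) cocycles to enlarge small continua of approximate characters to a definite size. In Section~\ref{s:fam} we use alternating (Lie) cocycles to make such continua branch. Repeating this produces a martingale, and in Section~\ref{s:main} we show that finite bidimension limits its length. Section~\ref{s:ex} contains the examples and can be read independently.

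The use of products of cocycles to control symmetric second cohomology, and hence to find analytic structure, is due to Pugach and White \cite{PW}; Section~\ref{s:Harr} gives a uniform and randomised version of their method. Approximate characters and alternating cocycles were studied by Johnson \cite{Joh86,Joh97}. Our way of exploiting sums in which each term omits one variable has a precedent in Osofsky's work \cite{Oso}, and Lemma~\ref{l:ladder} is an analogue of the passage from trees to orders in model theory \cite{Hod}.

\section{Preliminaries and notation}

\subsection{The universal cocycle}
All algebras are complex. We write $\ball$ for the closed unit ball of $A$, and $A^\sharp$ for its forced unitisation with the $\ell^1$-norm. The Hochschild coboundary of an $r$-linear map $T$ is
\begin{align*}
\delta T(a_1,\dots,a_{r+1})={}&a_1T(a_2,\dots,a_{r+1})+\sum_{j=1}^r(-1)^jT(a_1,\dots,a_ja_{j+1},\dots,a_{r+1})\\
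&+(-1)^{r+1}T(a_1,\dots,a_r)a_{r+1}.
\end{align*}
If $r\geq1$ and $\cH^r(A,X)=0$ for all $X$, then $\db A<r$; for unital $A$ it suffices to check this on unit-linked $X$ (see \cite{Hel}).

\emph{Until the end of the proof of Theorem~\ref{t:main}, $A$ is a commutative Banach algebra and $n=2s\geq4$ is an even integer with $n>\db A$.} A \emph{measure} will mean a countably supported probability measure, unless it is called a Loeb measure.

Let ${\sf D}=A^\sharp\ptp A^{\ptp n}$, with elementary tensors written as $b_0\,db_1\cdots db_n$. This is the Banach version of the bimodule of universal $n$-forms \cite{CQ}. The left action is on $b_0$, and the right action is
\begin{equation}\label{eq:right}
(b_0\,db_1\cdots db_n)b_{n+1}=b_0b_1\,db_2\cdots db_{n+1}+\sum_{j=1}^n(-1)^jb_0\,db_1\cdots d(b_jb_{j+1})\cdots db_{n+1}.
\end{equation}
The map $(a_1,\dots,a_n)\mapsto da_1\cdots da_n$ is a cocycle. It therefore equals $\delta h$ for some bounded $(n-1)$-linear map $h$ with values in ${\sf D}$. We fix $h$ and put
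\[ M=n!\,(1+\norm h),\qquad H(f_1,\dots,f_{n-1})=\sum_{\sigma\in S_{n-1}}\sgn(\sigma)\,h(f_{\sigma(1)},\dots,f_{\sigma(n-1)}). \]
Since $A$ is commutative, the inner terms of $\delta h$ cancel on antisymmetrising, and we obtain
\begin{equation}\label{eq:Lie}
\sum_{\sigma\in S_n}\sgn(\sigma)\,df_{\sigma(1)}\cdots df_{\sigma(n)}=\sum_{j=1}^n(-1)^{j-1}\bigl(f_jH(F_j)-H(F_j)f_j\bigr),
\end{equation}
where $F_j$ is the tuple $(f_1,\dots,f_n)$ with $f_j$ omitted.

For each $F\in(\ball)^{n-1}$ we have $\norm{H(F)}<M$. We may thus fix a measure $\mu_F$ on $A^\sharp_{[1]}\times(\ball)^n$ such that
\begin{equation}\label{eq:rep}
H(F)=M\int b_0\,db_1\cdots db_n\;d\mu_F(b_0,\dots,b_n).
\end{equation}
Let $\nu_F$ be the average of the distributions of $b_1,\dots,b_n$ under $\mu_F$; it is a measure on $\ball$.

\subsection{Infinitesimals and random variables}
We shall take many successive limits, and so we work in a countably saturated nonstandard extension, such as an ultrapower over $\mathbb N$ (see \cite{Cut}). Elements of $A$, functionals, maps, events and measures are from now on \emph{internal}, and we omit the stars. The constants $n$, $M$, $C$, $\kappa$ and $\theta$ are standard. A number is \emph{finite} if its modulus is less than some standard number. The symbols $\approx$ and $\lessapprox$ denote equality and inequality up to an infinitesimal.

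Call a condition \emph{closed} if it is the conjunction of countably many internal conditions. We use three consequences of saturation.
\begin{itemize}
\item Countably many closed conditions can be satisfied together if any finitely many can.
\item If $P(x,y)$ is closed, then so is `there exists $y$ with $P(x,y)$'.
\item If $\alpha(i)\lessapprox\beta$ for all $i$ in an internal set, then $\sup_i\alpha(i)\lessapprox\beta$. Such a statement is therefore closed, and can be integrated over $i$.
\end{itemize}

For a function $\xi$ on a probability space put
\[ \ess\xi=\sup\{\st\norm\xi_p : p\in\mathbb N\text{ standard}\}. \]
This is submultiplicative, by H\"older's inequality. When it is finite, all standard powers of $|\xi|$ are $S$-integrable, so $\ess\xi$ is the essential supremum of $\st|\xi|$ for the Loeb measure. We write $\xi\approx\eta$ if $\ess{\xi-\eta}=0$. When $\ess{\xi-\eta}<\infty$, this is equivalent to $\E|\xi-\eta|\approx0$. The phrase `almost surely' refers to the Loeb measure.

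An event is \emph{substantial} if its probability is not infinitesimal. \emph{Conditioning} always means restricting to a substantial event and renormalising; it does not increase $\ess\cdot$.

\subsection{Virtual characters}
The letter $\Omega$ will denote a hyperfinite probability space whose points have positive mass; up to relabelling it is a set of internal integers. If $T$ is a multilinear map on $A$ whose values are functions on $\Omega$, then $\norm T_p$ and $\ess T$ denote the suprema of the corresponding seminorms over arguments in $\ball$. Thus $\ess T=\sup_p\st\norm T_p$, and $T\approx0$ means $\ess T=0$.

\begin{defn}
A \emph{virtual character} on $\Omega$ is a map $x:\Omega\to A^*$, $\omega\mapsto x_\omega$, such that $\ess x\leq1$ and $x(ab)\approx x(a)x(b)$ for all $a,b\in\ball$. We extend it to $A^\sharp$ by $x(1)=1$.
\end{defn}

It is enough to require $\ess x<\infty$, since then $\ess{x(a)}^r=\ess{x(a^r)}\leq\ess x$ for $a\in\ball$ and all standard $r$. Given virtual characters $x$ and $y$, we let $\delta_{x,y}$ be the coboundary in which $A$ acts through $x$ on the left and through $y$ on the right.

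\begin{lemma}\label{l:Theta}
Let $U$ be $n$-linear, with $\ess U<\infty$ and $\delta_{x,y}U\approx0$. Define $\Theta$ on ${\sf D}$ by $\Theta(b_0\,db_1\cdots db_n)=x(b_0)U(b_1,\dots,b_n)$. Then $\ess\Theta\leq\ess U$, and
\[ \Theta(a\varphi)\approx x(a)\Theta(\varphi),\qquad\Theta(\varphi a)\approx\Theta(\varphi)y(a) \]
whenever $a\in A$ and $\varphi\in{\sf D}$ have finite norm.
\end{lemma}

\begin{proof}
By Minkowski's inequality it suffices to treat $\varphi=b_0\,db_1\cdots db_n$ with all $\norm{b_j}\leq1$. The first two assertions are then clear, and \eqref{eq:right} gives
\[ \Theta(\varphi a)-\Theta(\varphi)y(a)\approx x(b_0)\,\delta_{x,y}U(b_1,\dots,b_n,a)\approx0.\qedhere \]
\end{proof}

\section{Harrison cocycles and analytic discs}\label{s:Harr}

In this section $x$ is a virtual character on $\Omega$ and $\delta=\delta_{x,x}$. We write $\cup$ for the cup product of cochains, and put
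\[ C=2^{n+1}M,\qquad\kappa=\frac1{128\,C}. \]

\begin{propn}\label{p:Harr}
Let $u$ be a symmetric bilinear map with $\ess u<\infty$ and $\delta u\approx0$. Then $u\approx\delta\lambda$ for some linear $\lambda$ with $\ess\lambda\leq C\ess u$.
\end{propn}

\begin{proof}
We may assume that $\ess u=1$. The $s$-fold cup power $U$ of $u$ satisfies $\delta U\approx0$. Applying Lemma~\ref{l:Theta} and putting $T=\Theta\circ h$, we get
\[ U=\delta T+R,\qquad\ess T\leq\norm h,\qquad R\approx0. \]

Fix $\omega$ for the moment. Let $\partial$ be the operator on tensor powers of $A$ whose adjoint is $\delta$, and let $*$ be the signed shuffle product \cite[\S4.2]{Lod}. The signed sum of the inner faces of $\partial$ is a graded derivation for $*$, because $A$ is commutative. So is each of the two signed outer faces, whether or not $x_\omega$ is multiplicative. Hence $\partial(z^{*s})=s\,\partial z*z^{*(s-1)}$ for $z\in A\ptp A$.

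Moreover $U(z_1*\dots*z_s)=s!\prod_iu(z_i)$ for elementary tensors $z_i\in A\ptp A$. Indeed, if a shuffle feeds some copy of $u$ with letters from two different $z_i$, then interchanging these letters in the first such copy gives a shuffle with the same value and the opposite sign. The remaining shuffles permute whole pairs. Therefore
\begin{equation}\label{eq:power}
s!\,u(z)^s=s\,T(\partial z*z^{*(s-1)})+R(z^{*s}).
\end{equation}

Now fix a standard $p\geq2$, with conjugate index $q$. Let $z\in L^q(\Omega)\ptp A\ptp A$, regarded as a function of $\omega$, and let $\partial$ act pointwise. Given $\alpha>\norm z$ and $\beta>\norm{\partial z}$, write
\[ z_\omega=\alpha\int c(\omega,t)\,a_t\otimes b_t\,d\mu(t),\qquad\partial z_\omega=\beta\int c'(\omega,t)\,a'_t\,d\mu'(t), \]
where $a_t,b_t,a'_t\in\ball$ and $\norm{c(\cdot,t)}_q,\norm{c'(\cdot,t)}_q\leq1$. The functions $\gamma(\omega)=\norm{c(\omega,\cdot)}_{L^q(\mu)}$ and $\gamma'(\omega)=\norm{c'(\omega,\cdot)}_{L^q(\mu')}$ lie in the unit ball of $L^q(\Omega)$. By \eqref{eq:power} and H\"older's inequality,
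\[ |u(z)|^s\leq\beta\gamma'(\alpha\gamma)^{s-1}P+(\alpha\gamma)^sQ\quad\text{on }\Omega. \]
Here $P(\omega)$ is the $L^p(\mu'\times\mu^{s-1})$-norm of $T_\omega(a'_{t_1}*(a_{t_2}\otimes b_{t_2})*\dots*(a_{t_s}\otimes b_{t_s}))$, and $Q(\omega)$ is defined likewise from $R$ and $\mu^s$. There are at most $n!$ shuffles, so $\norm P_p\leq M$ and $\norm Q_p\approx0$. Taking $s$th roots and using H\"older's inequality again,
\[ \E|u(z)|\leq(M\beta)^{1/s}\alpha^{1-1/s}+\norm Q_p^{1/s}\alpha\leq\tfrac12\alpha+2^nM\beta. \]
Thus $|\E u(z)|\leq\frac12\norm z+\frac12C\norm{\partial z}$. The Hahn--Banach theorem, applied on the graph of $\partial$, yields $\lambda$ with $\norm\lambda_p\leq C/2$ and $\norm{u-\delta\lambda}_p\leq1/2$.

By saturation one $\lambda$ serves for all $p$. The remainder $u-\delta\lambda$ again satisfies our hypotheses, so we may iterate. A further use of saturation completes the proof.
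\end{proof}

\begin{defn}
A \emph{virtual continuum} on $\Omega$ is a system $K=(K_\omega)$ of non-empty, weak$^*$-compact, weak$^*$-connected subsets of $A^*$, such that every selection $x$ (meaning $x_\omega\in K_\omega$ for all $\omega$) is a virtual character. We write $x\in K$ for a selection.

We say that $K$ is \emph{wide}, with \emph{witness} $f\in\ball$, if there are $y,z\in K$ with $|y(f)-z(f)|\geq\kappa$ everywhere on $\Omega$. A \emph{disc centred at $x$} is a virtual continuum of the form
\begin{equation}\label{eq:disc}
\Delta_\omega=\Bigl\{x_\omega+\sum_{j=1}^Jt^jD_{j,\omega}:|t|\leq1\Bigr\},\qquad\norm{D_j}_2\leq2^{-j},
\end{equation}
where $J$ may be infinite.
\end{defn}

\begin{lemma}[Widening]\label{l:wide}
Let $K$ be a virtual continuum, and let $x,y\in K$ with $\ess{y-x}>0$. Then, after conditioning, either $K$ is wide or there is a wide disc centred at $x$.
\end{lemma}

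\begin{proof}
Put $D=y-x$. If $\ess D>\kappa$, then the event $|D(f)|\geq\kappa$ is substantial for some $f\in\ball$, and we are done.

Suppose that $\ess D\leq\kappa$. Since $\delta D\approx-D\cup D$, Proposition~\ref{p:Harr} gives $\lambda$ with $\delta(D-\lambda)\approx0$ and $\ess\lambda\leq C\ess D^2<\ess D$. Rescaling $D-\lambda$, we obtain $D_1$ with $\delta D_1\approx0$ and $\ess{D_1}=2\kappa$. Using the proposition repeatedly, solve
\begin{equation}\label{eq:higher}
\delta D_j\approx-\sum_{0<i<j}D_i\cup D_{j-i}\qquad(j=2,3,\dots).
\end{equation}
This is possible because the right-hand side is symmetric, and its coboundary is $\approx0$ by the earlier equations. We have $\ess{D_j}\leq C\sum_i\ess{D_i}\ess{D_{j-i}}$, so the usual bound on Catalan numbers gives
\[ \ess{D_j}\leq2\kappa(8C\kappa)^{j-1}=2\kappa\,16^{1-j}. \]

By saturation the sequence extends to an internal one with $\norm{D_j}_J\leq3\kappa\,16^{1-j}$ for all $j\leq J$, where $J$ is infinite. Define $\Delta$ by \eqref{eq:disc}. A selection has the form $x+\sum t^jD_j$ for a function $t$ with $|t|\leq1$. It is a virtual character: by \eqref{eq:higher} the coefficient of each standard power of $t$ in its multiplicative defect is $\approx0$, and the tails are geometrically small.

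The selection with $t=1$ is at distance at least $2\kappa-\kappa/5>\kappa$ from $x$, so $\Delta$ becomes wide after conditioning. Conditioning increases $\norm{D_j}_J$ by at most a factor $\approx1$, and so the bounds in \eqref{eq:disc} still hold.
\end{proof}

\section{Families of virtual continua}\label{s:fam}

We shall modify virtual continua repeatedly while preserving earlier choices. The next definition records what has to be preserved.

\begin{defn}
Let $\Omega_0$ be a hyperfinite set. A \emph{scene} over $\Omega_0$ is a virtual continuum $K$ on some $\Omega$, together with a map $\Omega\to\Omega_0$; we denote it by $(\Omega,K)$. A \emph{family} over $\Omega_0$ is a set $\cS$ of scenes that is defined by a closed condition, contains a wide scene, and is stable under
\begin{itemize}
\item[(F1)] conditioning, and passing to $\Omega\times\{1,\dots,W\}$, where the second factor is hyperfinite and has the uniform measure;
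\item[(F2)] replacing $K$ by a smaller virtual continuum;
\item[(F3)] replacing $K$ by $K\cup\Delta$, where $\Delta$ is a wide disc centred at a selection of $K$.
\end{itemize}
Given a map $\Omega_1\to\Omega_0$, a family over $\Omega_1$ \emph{refines} $\cS$ if its scenes, viewed over $\Omega_0$, belong to $\cS$.
\end{defn}

Objects defined on $\Omega_0$ will be pulled back to $\Omega$ without comment. No condition is imposed on the image measure, so we must distinguish between statements that hold everywhere on $\Omega_0$, which persist, and statements that hold almost surely, which need not.

If $(\Omega_1,K_1)\in\cS$ is wide, let $\cS[K_1]$ consist of the scenes $(\Omega,K)$ over $\Omega_1$ for which there exists $(\Omega,L)\in\cS$ with $K\cup K_1\subseteq L$. This is a closed condition, it holds for $(\Omega_1,K_1)$, and it is preserved by (F1)--(F3). Thus $\cS[K_1]$ is a family, and by (F2) it refines $\cS$. We say that it is obtained by \emph{marking} $K_1$. Unwinding the definitions gives the following fact.
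\begin{itemize}
\item[(M)] Suppose that $\cS'$ comes from $\cS$ by finitely many refinements, and that $(\Omega,K)\in\cS'$. Then there is $(\Omega,L)\in\cS$ such that $L$ contains $K$ and every continuum marked on the way.
\end{itemize}

\begin{notn}
If $m$ is a measure on $\ball$, we regard functionals on $A$ as elements of $L^2(m)$, whose norm and inner product are written $\norm\cdot_m$ and $\ip\cdot\cdot_m$. For $x,y:\Omega\to A^*$ we put $d_m(x,y)=(\E\norm{x-y}_m^2)^{1/2}$. Note that the function $\omega\mapsto\norm{x_\omega}_m$ has seminorm at most $\ess x$.
\end{notn}

\subsection*{A maximum principle}

\begin{lemma}[Freezing]\label{l:freeze}
Let $\cS$ be a family over $\Omega_0$ and let $m$ be a measure on $\ball$. There exist a refinement $\cS'$, over some $\Omega_1$, and a map $X:\Omega_1\to A^*$, such that $d_m(y,X)\approx0$ for every selection $y$ of every scene in $\cS'$.

Suppose also that $e:\Omega_0\to L^2(m)$ has finite supremum norm, that $\beta>0$ is standard, and that $\re\ip xe_m\geq\beta$ everywhere for some selection $x$ of a wide scene in $\cS$. Then we may arrange that $\re\ip Xe_m\geq\beta/2$ everywhere on $\Omega_1$.
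\end{lemma}

\begin{proof}
If no $e$ is given, take $e=0$ and $\beta=1$. Put
\[ V_x=\re\ip xe_m+\tfrac14\beta\norm x_m^2. \]
Let $v$ be the supremum of $\operatorname{ess\,sup}\st V_x$ over all selections $x$ of wide scenes in $\cS$. Then $v$ is finite, and $\E V_x\lessapprox v$ for all such $x$. Under the additional hypothesis, $v\geq\beta$.

Let $\veps>0$ be standard. Suppose that $x$ is a selection of a scene in $\cS$ with $\E V_x\geq v-\veps$, and that $\Delta$ is a wide disc centred at $x$. Then $(\Omega,\Delta)\in\cS$ by (F3) and (F2). Averaging over the selections given by constant $t$ on the unit circle, we find that
\[ \E V_x+\tfrac14\beta\sum_j\E\norm{D_j}_m^2\lessapprox v. \]
Consequently
\begin{equation}\label{eq:small}
d_m(y,x)\leq\eta(\veps):=\sum_{j\geq1}\min\bigl(2^{-j},\sqrt{5\veps/\beta}\,\bigr)\qquad(y\in\Delta),
\end{equation}
and $\eta(\veps)\to0$ as $\veps\to0$.

Now let $\veps<\kappa/2$. After conditioning, there are a wide scene $(\Omega,K)\in\cS$, with witness $f$, and $x\in K$ with $V_x\geq v-\veps$ everywhere. The function
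\[ g_\omega(\psi)=\norm{\psi-x_\omega}_m+|\psi(f)-x_\omega(f)| \]
is weak$^*$-continuous on $K_\omega$ and takes a value greater than $\veps$. Let $K'_\omega$ be the component of $x_\omega$ in $\{\psi\in K_\omega:g_\omega(\psi)\leq\veps\}$. In a compact connected Hausdorff space, each component of a proper closed subset meets the boundary of that subset \cite[\S6.1]{Eng}. Hence there is $y\in K'$ with $g_\omega(y_\omega)=\veps$ for all $\omega$, and so $\ess{y-x}\geq\veps/2$.

Apply Lemma~\ref{l:wide} to $K'$. Using \eqref{eq:small} in the case of a disc, we obtain a wide scene in $\cS$ that has $x$ as a selection, and all of whose selections lie within $\max(\veps,\eta(\veps))$ of $x$ for $d_m$. Since $\veps$ was arbitrary, saturation gives a wide scene $(\Omega_1,K_1)\in\cS$ and $X\in K_1$ such that
\[ V_X\gtrapprox v\ \text{ everywhere},\qquad d_m(y,X)\approx0\quad(y\in K_1). \]
We condition on the event $\norm X_m^2\leq3/2$. If $v\geq\beta$, it follows that $\re\ip Xe_m\geq\beta/2$ everywhere.

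Let $\cS'$ consist of the scenes $(\Omega,K)$ over $\Omega_1$ that belong to $\cS$ and satisfy $d_m(y,X)\approx0$ for all $y\in K$. This is a closed condition, it holds for $(\Omega_1,K_1)$, and it is preserved by (F1) and (F2). If $x\in K$, then $\E V_x\approx\E V_X\gtrapprox v$. By \eqref{eq:small}, every selection $y$ of a wide disc centred at $x$ therefore has $d_m(y,X)\approx0$. A selection of $K\cup\Delta$ is pieced together from one of $K$ and one of $\Delta$, so (F3) holds as well.
\end{proof}

When $m$ is the point mass at $f$, we say that $f$ has been \emph{frozen}.

\subsection*{Ladders and branching}

\begin{lemma}\label{l:ladder}
Let $\cS$ be a family and let $R$ be a standard integer. There are a wide scene $(\Omega,L)\in\cS$, selections $x_1,\dots,x_R\in L$ and elements $f_1,\dots,f_R\in\ball$ such that, almost surely,
\[ |x_j(f_i)|\leq\kappa/20\quad(j<i),\qquad|x_i(f_i)|\gtrapprox\kappa/10,\qquad x_j(f_i)\approx x_i(f_i)\quad(j>i). \]
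\end{lemma}

\begin{proof}
We refine $\cS$ finitely many times. Suppose that $f_j$ and $x_j$ have been chosen for $j<i$, each $x_j$ being a selection of a marked continuum. By (M), these $x_j$ are virtual characters on all later scenes. Partition the polydisc of radius $2$ in $\C^{i-1}$ into a standard number of cells, each of diameter at most $\kappa/10$ in the maximum norm.

For $t=1,2,\dots$ proceed as follows. Choose a wide scene $(\Omega^t,K^t)$ in the current family, with witness $g_t$. Condition so that $(x_j(g_t))_{j<i}$ lies everywhere in a single cell, and mark $K^t$. If this cell has not occurred before, freeze $g_t$ and continue.

Eventually the cell at some step $t$ repeats the cell at a step $r<t$. Put $f_i=(g_t-g_r)/2$. Then $|x_j(f_i)|\leq\kappa/20$ everywhere on $\Omega^t$, for $j<i$. Since $g_r$ is frozen, two selections of $K^t$ differ at $f_i$ by $\gtrapprox\kappa/2$ almost surely. After conditioning, one of them, say $y$, satisfies $|y(f_i)|\geq\kappa/5$ everywhere. Freeze $f_i$, taking $\beta=\kappa/5$ and taking for $e$ the phase of $y(f_i)$; the resulting $X$ has $|X(f_i)|\geq\kappa/10$ everywhere. Finally, mark a wide scene of the new family and let $x_i$ be one of its selections.

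After $R$ stages, take a wide scene $(\Omega,K)$ in the last family and obtain $L$ from (M). Applying (M) also to the family that froze $f_i$, we see that $x_j(f_i)$ is almost surely infinitely close to the frozen value, for all $j\geq i$.
\end{proof}

\begin{lemma}[Branching]\label{l:branch}
There is a standard $\theta\in(0,1)$, depending only on $n$ and $M$, with the following property. Every family contains a wide scene $(\Omega,L)$ for which there are an infinite $W$, a measure $m$ on $\ball$, selections $y_1,\dots,y_W\in L$, and functions $e_1,\dots,e_W$ on $\Omega\times\ball$ bounded by $4$, such that everywhere on $\Omega$
\begin{equation}\label{eq:branch}
\re\ip{y_i}{e_i}_m\geq\theta,\qquad|\ip{e_i}{e_j}_m|\leq1/W\quad(i\neq j).
\end{equation}
\end{lemma}

\begin{proof}
Put $\tau=(\kappa/40)^n/(2n^2M)$ and $\theta=\tau^2/4$. By saturation it suffices to treat each standard $W$. Apply Lemma~\ref{l:ladder} with $R$ large.

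Given indices $j_0<i_1<j_1<\dots<i_n<j_n$, put $D_r=x_{j_r}-x_{j_{r-1}}$. Lemma~\ref{l:Theta} applies to $U=D_1\cup\dots\cup D_n$, with $x_{j_0}$ on the left and $x_{j_n}$ on the right. We apply $\Theta$ to \eqref{eq:Lie} for the tuple $(f_{i_1},\dots,f_{i_n})$.

The left-hand side becomes $\det[D_l(f_{i_r})]$. Almost surely the entries with $l>r$ are infinitesimal, and the diagonal entries have modulus $\gtrapprox\kappa/20$. On the right-hand side we use \eqref{eq:rep}. Since $(|x_j(b)|-1)_+\approx0$ for all $b$ of norm at most $1$, we obtain, almost surely,
\[ (\kappa/20)^n\lessapprox2^nM\sum_{r=1}^n\int|D_r(b_r)|\,d\mu_{F_r}\leq2^nnM\sum_{r=1}^n\norm{D_r}_{\nu_{F_r}}. \]
Let $\tilde x_j(b)$ equal $x_j(b)$ where $|x_j(b)|\leq2$, and $0$ elsewhere. Almost surely $\norm{\tilde x_j-x_j}_{\nu_F}\approx0$ for each of the finitely many tuples $F$ in question. Hence for almost every $\omega$, and every choice of indices, there is $r$ such that
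\[ \norm{\tilde x_{j_r}-\tilde x_{j_{r-1}}}_{\nu_{F_r}}\geq\tau. \]
The important point is that $F_r$ does not depend on $j_{r-1}$, $i_r$ or $j_r$.

Fix such an $\omega$ and colour each $(2n+1)$-subset of $\{1,\dots,R\}$ by a corresponding $r$. Ramsey's theorem gives a monochromatic set whose size tends to infinity with $R$. Fix all indices other than $j_{r-1},i_r,j_r$ at the two ends of this set, and keep every second element of what remains. This produces one measure $m=\nu_F$ and a large set of indices $j$ for which the $\tilde x_j$ are pairwise at least $\tau$ apart in $L^2(m)$.

Let $\veps=\min(1/(4W),\tau^2/8)$. By Ramsey's theorem again, we can find among these indices $p_1<q_1<\dots<p_W<q_W$ on which the numbers $\norm{\tilde x_j}_m^2$ are constant to within $\veps$, and so are the numbers $\ip{\tilde x_j}{\tilde x_{j'}}_m$ for $j<j'$. Put $y_i=x_{p_i}$ and $e_i=\tilde x_{p_i}-\tilde x_{q_i}$. Then $|\ip{e_i}{e_j}_m|\leq4\veps$ for $i\neq j$, and
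\[ 2\re\ip{y_i}{e_i}_m\approx\norm{e_i}_m^2+\norm{\tilde x_{p_i}}_m^2-\norm{\tilde x_{q_i}}_m^2\geq\tau^2-2\veps. \]
Thus \eqref{eq:branch} holds at $\omega$.

The size of $R$ needed for this does not depend on $\omega$, and the number of possible choices of $F$, $(p_i)$ and $(q_i)$ is standard. One choice therefore works on a substantial event, on which we condition.
\end{proof}

\section{A martingale obstruction to finite bidimension}\label{s:main}

Given measures $m_1,\dots,m_k$ on $\ball$, let $\overline m_k$ be the average of $m_k$ and of the measures
\[ \int\nu_{(f_1,\dots,f_{n-1})}\,dm_{k_1}(f_1)\cdots dm_{k_{n-1}}(f_{n-1})\qquad(1\leq k_1<\dots<k_{n-1}=k). \]

\begin{propn}\label{p:tower}
Suppose that $\Phi_A$ is not totally disconnected, and let $N$ be standard. Then there are a virtual character $x$ on some $\Omega$, algebras of events $\cF_0\subseteq\dots\subseteq\cF_N$ with conditional expectations $E_0,\dots,E_N$, measures $m_1,\dots,m_N$ on $\ball$, functions $w_1,\dots,w_N$ on $\Omega\times\ball$ bounded by $8/\theta$, and an infinitesimal $\veps$, such that
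\begin{align}
&\int x(f)w_k(f)\,dm_k(f)\approx1,\label{eq:T1}\\
&\int\norm{E_l(\psi w_k(f))}_2^2\,dm_k(f)\leq\veps\norm\psi_4^2&&(l<k,\ \psi:\Omega\to\C),\label{eq:T2}\\
&\int\norm{x(b)-E_lx(b)}_2^2\,d\overline m_k(b)\approx0&&(l\geq k).\label{eq:T3}
\end{align}
\end{propn}

\begin{proof}
The weak$^*$-closure of a non-trivial connected subset of $\Phi_A$ gives a virtual continuum on a one-point space, to which Lemma~\ref{l:wide} applies. So wide scenes exist, and the set of all scenes over a point is a family. We refine it in $N$ stages.

At stage $k$, apply Lemma~\ref{l:branch} to the current family, obtaining $(\Omega_k,L)$, $W$, $m_k$, $(y_i)$ and $(e_i)$. On $\Omega_k^+=\Omega_k\times\{1,\dots,W\}$ the $y_i$ form a single selection of $L$, and the $e_i$ form a single function $e^k$. Consider those scenes over $\Omega_k^+$ that belong to the current family and whose image measure $P$ on $\Omega_k^+$ satisfies
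\begin{equation}\label{eq:diffuse}
\sum_{\omega\in\Omega_k}\max_iP(\omega,i)\approx0.
\end{equation}
This closed condition is preserved by (F1)--(F3) and holds for $(\Omega_k^+,L)$, so these scenes form a family. Apply Lemma~\ref{l:freeze} to it, with $m=\overline m_k$, $e=e^k\,dm_k/d\overline m_k$ and $\beta=\theta$. We obtain the next family, and a map $X_k$ with $\re\ip{X_k}{e^k}_{m_k}\geq\theta/2$ everywhere. Put
\[ w_k=\overline{e^k}\big/\ip{X_k}{e^k}_{m_k}. \]

After stage $N$, take any scene $(\Omega,K)$ in the last family and any $x\in K$. Let $\cF_{k-1}$ be generated by the map $\Omega\to\Omega_k$, and let $\cF_N$ consist of all events. Then $X_k$ is $\cF_k$-measurable and $d_{\overline m_k}(x,X_k)\approx0$. This gives \eqref{eq:T1} and \eqref{eq:T3}.

It suffices to prove \eqref{eq:T2} for $l=k-1$. Let $\omega,\omega'$ be conditionally independent copies over $\cF_{k-1}$. The left-hand side of \eqref{eq:T2} equals
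\[ \E\bigl[\psi(\omega)\overline{\psi(\omega')}\,\ip{w_k(\omega)}{w_k(\omega')}_{m_k}\bigr]. \]
By \eqref{eq:diffuse}, the probability that $\omega$ and $\omega'$ have the same image in $\Omega_k^+$ is infinitesimal. When their images differ, the inner product is at most $4/(\theta^2W)$ in modulus, by \eqref{eq:branch}. So the inner product has infinitesimal $L^2$-norm, and H\"older's inequality gives \eqref{eq:T2}.
\end{proof}

\begin{thm}\label{t:main}
Let $A$ be a commutative Banach algebra with $\db A<\infty$. Then $\Phi_A$ is totally disconnected.
\end{thm}

\subsection*{The proof of Theorem~\ref{t:main}}
Suppose not, and apply Proposition~\ref{p:tower} with $N$ large. We regard functions on $\Omega$ as multiplication operators, and write $Y^t$ for the transpose of an operator $Y$ with respect to the pairing $\E(\phi\psi)$. Each $E_l$ is contractive on every $L^p$. Hence H\"older's inequality applies to products of multiplication operators and conditional expectations just as it does to products of functions; all errors below are estimated in this way.

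Choose indices $l_1<k_1<l_2<k_2<\dots<l_n<k_n$ in $\{1,\dots,N\}$, and define an operator-valued map on ${\sf D}$ by
\[ \Theta(b_0\,db_1\cdots db_n)=\sum_{\pi\in S_n}\sgn(\pi)\,x(b_0)\,[E_{l_{\pi(1)}},x(b_1)]\cdots[E_{l_{\pi(n)}},x(b_n)]. \]
Each map $b\mapsto[E_l,x(b)]$ is a derivation, up to the multiplicative defect of $x$. The calculation in Lemma~\ref{l:Theta} therefore shows that
\[ \Theta(a\varphi)v\approx x(a)\Theta(\varphi)v,\qquad\Theta(\varphi a)v\approx\Theta(\varphi)x(a)v \]
whenever $\norm a$, $\norm\varphi$ and $\ess v$ are finite.

Let $f_1,\dots,f_n$ be independent random elements of $\ball$, where $f_j$ has distribution $m_{k_j}$, and let $\mathbf E$ denote expectation over these and over $\Omega$. Put
\[ v=\prod_iw_{k_i}(f_i),\qquad v_j=\prod_{i\neq j}w_{k_i}(f_i),\qquad\Psi_j=\mathbf E\bigl[\Theta(H(F_j))v_j\bigr]. \]
We apply $\mathbf E[\Theta(\,\cdot\,)v]$ to both sides of \eqref{eq:Lie}.

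\subsubsection*{Step 1: the left-hand side is $\approx1$}
By \eqref{eq:T3} we may replace $x(f_j)$ by $\xi_j=E_{k_j}x(f_j)$. Since $[E_{l_i},\xi_j]=0$ for $i>j$, only the terms with $\pi=\sigma$ survive. Writing $c_j=[E_{l_j},\xi_j]$, we are left with
\[ \sum_{\sigma\in S_n}\mathbf E\bigl[v\cdot c_{\sigma(n)}^t\cdots c_{\sigma(1)}^t1\bigr]. \]
If $\phi$ is $\cF_{l_j}$-measurable, then $c_j^t\phi=(\xi_j-E_{l_j}\xi_j)\phi$. This function is $\cF_{k_j}$-measurable, and it is annihilated by $c_i^t$ for every $i<j$. So only the identity permutation contributes, and the sum is
\[ \approx\E\prod_{j=1}^n\int\bigl(x(f)-E_{l_j}x(f)\bigr)w_{k_j}(f)\,dm_{k_j}(f). \]
Put $\zeta=\int(E_{l_j}x(f))\,w_{k_j}(f)\,dm_{k_j}(f)$. By \eqref{eq:T2},
\[ \E|\zeta|^2=\int\E\bigl[x(f)\,E_{l_j}(\bar\zeta w_{k_j}(f))\bigr]\,dm_{k_j}(f)\approx0. \]
Together with \eqref{eq:T1}, this shows that each factor in the product is $\approx1$.

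\subsubsection*{Step 2: $|\Psi_j|\geq1/n$ for some $j<n$}
Consider first $\mathbf E[x(f_j)\Theta(H(F_j))v]$. By \eqref{eq:rep}, on expanding the commutators, it is an integral of terms
\[ \E\bigl[x(f_j)\,YE_{l_1}Z(v_jw_{k_j}(f_j))\bigr] \]
with finite total weight. Here $Y$ and $Z$ are products of operators $x(b_r)$ and $E_{l_i}$, and they do not depend on $f_j$. Since $Z$ commutes with multiplication by $\cF_{l_1}$-measurable functions, we have $E_{l_1}Z\phi=E_{l_1}((Z^t1)\phi)$ for all $\phi$. Integrating over $f_j$ and using \eqref{eq:T2} with $\psi=v_jZ^t1$, we see that $\mathbf E[x(f_j)\Theta(H(F_j))v]\approx0$.

Next, integrating over $f_j$ and using \eqref{eq:T1} gives $\mathbf E[\Theta(H(F_j))x(f_j)v]\approx\Psi_j$. Combining these facts with Step~1,
\[ 1\approx\sum_{j=1}^n(-1)^j\Psi_j. \]
Every term of $\Psi_n$ contains a commutator $[E_{l_n},x(b_r)]$, which is unchanged if we subtract $E_{l_n}x(b_r)$ from $x(b_r)$. The distribution of $b_r$ is dominated by a standard multiple of $\overline m_{k_{n-1}}$, and $l_n>k_{n-1}$. Hence $\Psi_n\approx0$ by \eqref{eq:T3}, and the assertion follows.

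\subsubsection*{Step 3: an orthogonality estimate}
Fix $j<n$, and fix all the indices except $l_j,k_j,l_{j+1}$. This fixes the distributions of $F_j$ and $v_j$. The definition of $\Theta$ is multilinear and alternating in $E_{l_1},\dots,E_{l_n}$, so we may replace $E_{l_{j+1}}$ by the projection $Q=E_{l_{j+1}}-E_{l_j}$. Then $\Psi_j$ is $M$ times a sum of $2^nn!$ terms, each of which is an average of expressions
\[ \pm\E\bigl[(Y^t1)\,Q(Zv_j)\bigr],\qquad\norm{Y^t1}_2\lessapprox1,\quad\norm{Zv_j}_2\lessapprox(8/\theta)^{n-1}. \]
The operator $E_{l_j}$ occurs in just one of $Y$ and $Z$. Thus one of the functions $Y^t1$ and $Zv_j$ is independent of the three varying indices, and we let $Q$ act on that one.

Now let $(l_j,k_j,l_{j+1})$ run through triples for which the intervals $(l_j,l_{j+1}]$ are disjoint. The projections $Q$ are then mutually orthogonal, so the inequalities of Bessel and Minkowski give
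\begin{equation}\label{eq:Bessel}
\Bigl(\sum|\Psi_j|^2\Bigr)^{1/2}\leq C_1:=2^nn!\,M(8/\theta)^n.
\end{equation}
The constant $C_1$ does not depend on $N$.

\medskip
To finish, colour each $2n$-subset of $\{1,\dots,N\}$ by an index $j$ given by Step~2. If $N$ is large enough, Ramsey's theorem gives a monochromatic set with more than $2n+3n^2C_1^2$ elements. Fix the indices other than $l_j,k_j,l_{j+1}$ at its two ends. The rest of the set contains more than $n^2C_1^2$ successive disjoint triples, each with $|\Psi_j|\geq1/n$. This contradicts \eqref{eq:Bessel}, and Theorem~\ref{t:main} is proved.\qed

\begin{coroll}
Let $A$ be a commutative Banach algebra with $\db A<\infty$. Then $A$ has no non-zero bounded point derivation at any character. If $A$ is unital and has no non-trivial idempotents, then it has only one maximal ideal.
\end{coroll}

\begin{proof}
Suppose that there is a non-zero bounded point derivation at $x\in\Phi_A$. Rescale it to obtain $D_1$ of norm $2\kappa$, and solve \eqref{eq:higher} on a one-point space. Taking standard parts gives a non-constant continuous family of characters $x+\sum t^jD_j$, for small $t$. This contradicts Theorem~\ref{t:main}. For the second statement, $\Phi_A$ is connected by Shilov's idempotent theorem, and so it is a single point.
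\end{proof}

\begin{remstar}
Theorem~\ref{t:main} would be false if only dual coefficient modules were considered, since $C[0,1]$ is amenable. Our proof also uses the bimodule ${\sf D}$, and we make no claim about the one-sided global dimension.
\end{remstar}

\section{Construction of some algebras of bidimension two}\label{s:ex}

In this section all objects are standard.

\begin{thm}\label{t:example}
Let $Z$ be an infinite, totally disconnected, compact metrizable space. There is a separable unital Banach function algebra $B$ with $\Phi_B=Z$ and $\db B=2$.
\end{thm}

We first build a countable tree of non-empty clopen subsets of $Z$, called \emph{nodes}, with root $Z$. In each node $I$ of level $l$ choose a point $z_I$, and partition $I\setminus\{z_I\}$ into at most countably many non-empty clopen sets of diameter at most $2^{-l}$. These are the children of $I$. Any two nodes are nested or disjoint, and the nodes separate points. Their indicator functions $\chi_I$ therefore span the algebra $B_0$ of locally constant functions.

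For a node $I\neq Z$ with parent $\hat I$, put $e_I=\chi_{\hat I}-\chi_I$. For any node $I$, let $B_I$ be the span of $1$ and of those $e_J$ with $I\subseteq J\neq Z$. It is a subalgebra, whose minimal idempotents are these $e_J$ together with $\chi_I$.

For a finitely supported scalar family $\alpha=(\alpha_I)_{I\neq Z}$, let $\norm\alpha$ be the infimum of $\sum_t\norm{\alpha^t}_\infty$ over finite decompositions $\alpha=\sum_t\alpha^t$ in which each $\alpha^t$ is supported on a finite chain. This is a lattice norm, so the completion $E$ is a sequence space. Define a contraction
\[ \C\oplus_1E\to C(Z),\qquad(c,\alpha)\mapsto f=c+\sum\alpha_Ie_I. \]
This map is injective. Indeed, $f(z_{\hat I})-f(z_I)=\alpha_I-\sum_{\hat J=I}\alpha_J$, so if $f=0$ then the sum of $|\alpha_I|$ over level $l$ is non-decreasing in $l$. On the other hand, this sum is bounded by $\norm\alpha$, and hence tends to zero for every $\alpha\in E$.

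Let $B$ be the image, with the norm of $\C\oplus_1E$. On each $B_I$ we have $\norm f_\infty\leq\norm f\leq3\norm f_\infty$. By the definition of the norm, \emph{a bilinear map on $B_0$ is bounded if it is bounded on the sets $B_I\times B_J$, uniformly in $I$ and $J$.}

\begin{lemma}\label{l:B}
Under an equivalent norm, $B$ is a Banach algebra with character space $Z$.
\end{lemma}

\begin{proof}
Let $a\in B_I$ and $b\in B_J$. If $I$ and $J$ are nested, then one of the two algebras contains the other, and the product is bounded. Otherwise let $L$ be the smallest node containing both, and let $p$, $q$ be the indicators of the children of $L$ containing $I$, $J$ respectively. The function $a$ is constant on the support of $\chi_L-p$, and similarly for $b$. Hence
\begin{equation}\label{eq:split}
a=a'+a'',\quad b=b'+b'',\qquad a',b'\in B_L,\quad a''=pa''\in B_I,\quad b''=qb''\in B_J,
\end{equation}
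with supremum norms at most doubled. Then $ab=a'b+a''b'$, where $a'b\in B_J$ and $a''b'\in B_I$. So multiplication is bounded. Finally, $B_0$ is dense in $B$, and its characters are the point evaluations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:example}]
By Helemskii's theorem $\db B\geq2$. It remains to show that each bounded $3$-cocycle $U$, with values in a unit-linked Banach $B$-bimodule, has a bounded primitive.

The algebra $B_0$ is the union of an increasing sequence of algebras of the form $\C^r$, on which all cocycles of positive degree are coboundaries. A primitive of $U$ on one of them can therefore be extended to the next. Thus $U=\delta V$ on $B_0$, for some bilinear map $V$ that need not be bounded.

\medskip\noindent{\bf Claim.} After subtracting a coboundary $\delta\lambda$ from $V$, we may assume that
\begin{itemize}
\item[(a)] $pV(p,p)p=(1-p)V(p,p)(1-p)=0$ whenever $p=e_I$;
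\item[(b)] $pV(p,q)q=0$ whenever $(p,q)=(e_I,e_J)$ with $I,J$ distinct and nested, or $(p,q)=(\chi_I,\chi_J)$ with $I,J$ distinct children of one node.
\end{itemize}

To see this, enumerate the nodes so that parents precede their children. Put $\lambda(1)=0$ and choose $y=\lambda(e_I)$ in turn, noting that $\lambda(\chi_I)=\lambda(\chi_{\hat I})-y$. The conditions that involve $I$ and earlier nodes prescribe the following finitely many corners of $y$:
\[ e_Iye_I,\qquad(1-e_I)y(1-e_I),\qquad e_Iye_J,\quad e_Jye_I,\qquad\chi_Iy\chi_{J'},\quad\chi_{J'}y\chi_I. \]
Here $J\supsetneq I$, and $J'$ is an earlier sibling of $I$. The corresponding rectangles in $Z\times Z$ are pairwise disjoint, so these corners can be chosen independently. This proves the claim.

\medskip
For $p=e_I$, condition (a) and the equation $\delta V=U$ give $V(p,p)=(2p-1)U(p,p,p)$. Now let $q=e_J$, with $I$ and $J$ distinct and nested. Evaluating $\delta V=U$ at $(p,p,q)$ and $(p,q,q)$, and using (b), we find that $V(p,q)=G(p,q)$, where
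\[ G(p,q)=pU(p,q,q)-U(p,p,q)-p(2q-1)U(q,q,q)-(2p-1)U(p,p,p)q. \]
Thus for $a=\sum\alpha_Ie_I$ and $b=\sum\beta_Ie_I$, with both sums over the same chain,
\begin{equation}\label{eq:chain}
V(a,b)=\sum_{I,J}\alpha_I\beta_JG(e_I,e_J)+\sum_I\alpha_I\beta_I\bigl(V(e_I,e_I)-G(e_I,e_I)\bigr).
\end{equation}
Each term of $G(p,q)$ is a fixed bounded multilinear map, evaluated at one or more copies of $p$ and one or more copies of $q$. Averaging over independent $r$th roots of unity $\epsilon_I$ gives
\[ \sum_I\alpha_Ie_I^{\otimes r}=\E\Bigl[\Bigl(\sum\epsilon_I\alpha_Ie_I\Bigr)\otimes\Bigl(\sum\epsilon_Ie_I\Bigr)^{\otimes(r-1)}\Bigr], \]
and this has projective norm at most $\norm\alpha_\infty$. Hence \eqref{eq:chain} is bounded by a fixed multiple of $\norm\alpha_\infty\norm\beta_\infty$. Also $V(1,b)=U(1,1,b)+V(1,1)b$ and $V(a,1)=aV(1,1)-U(a,1,1)$. So $V$ is bounded on $B_I\times B_I$, uniformly in $I$.

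Finally, let $a\in B_I$ and $b\in B_J$ with $I$ and $J$ disjoint, and use \eqref{eq:split}. We have just bounded $V(a',b)$ and $V(a'',b')$, so only $V(a'',b'')$ remains. By (b) we have $a''V(p,q)b''=0$. Evaluating $\delta V=U$ at $(a'',p,b'')$ and $(p,q,b'')$ therefore gives
\[ V(a'',b'')=a''U(p,q,b'')-U(a'',p,b'')-a''V(q,b'')-V(a'',p)b''. \]
Since $p\in B_I$ and $q\in B_J$, this too is uniformly bounded. Thus $V$ extends to a bounded primitive of $U$ on $B$.
\end{proof}

Since $\db\C^r=0$, Theorems \ref{t:main} and \ref{t:example} give the following classification.

\begin{coroll}
For a non-empty compact metrizable space $Z$, the following are equivalent:
\begin{itemize}
\item[$(i)$] $Z$ is the character space of a commutative Banach algebra of finite bidimension;
\item[$(ii)$] $Z$ is the character space of a unital Banach function algebra of bidimension at most $2$;
\item[$(iii)$] $Z$ is totally disconnected.
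\end{itemize}
\end{coroll}

\end{document}
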